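\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\counterwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vg}{\mathbf{g}}

\title{On triangles and fans in dense point-line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By the Szemer\'edi--Trotter theorem, $n$ points and $n$ lines in the plane have $O(n^{4/3})$ incidences. Solymosi used the regularity method to improve this to $o(n^{4/3})$ for arrangements without triangles. We prove the bound $n^{4/3}\exp(-(\log n)^c)$ for an absolute constant $c>0$. More generally, every large arrangement exceeding this bound contains a fan with $\exp((\log n)^c)$ spokes. This confirms a conjecture of Suk and Tomon in a strong form, and the number of spokes cannot be raised to a power of $n$. The proof shows that an optimally weighted part of any counterexample is defined over a number field of small degree, and then reduces it modulo many primes.
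\end{abstract}

\section{Introduction}\label{sec_intro}

An \textit{arrangement} $(P,L)$ consists of a finite point set $P$ and a finite line set $L$ in $\mathbb{R}^2$. Its set of \textit{incidences} is $I(P,L)=\{(p,\ell)\in P\times L: p\in\ell\}$. Szemer\'edi and Trotter \cite{SzT} proved that
\begin{equation}\label{st}
|I(P,L)| = O\left(|P|^{2/3}|L|^{2/3}+|P|+|L|\right).
\end{equation}
This bound is attained by integer grids and by their analogs in other number fields \cite{GS}, and a basic problem is to decide which features of these examples are shared by all arrangements that come close to \eqref{st}. The first answer was given by Solymosi \cite{Sol}. A \textit{$k$-clique in general position} is a set of $k$ points of $P$, no three collinear, any two of which span a line of $L$. For $k=3$ we call it a \textit{triangle}.

\begin{theorem}[Solymosi]\label{solymosi}
Fix $k\geq 3$. An arrangement of $n$ points and $n$ lines with no $k$-clique in general position has $o(n^{4/3})$ incidences.
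\end{theorem}

\noindent Suk and Zeng \cite{SZ} obtained a counterpart for the Guth--Katz bound \cite{GK} in $\mathbb{R}^3$, and Suk and Zhou \cite{SZh} obtained one for curves. The proofs in \cite{Sol,SZ} cut the arrangement into cells and apply the regularity method inside one cell, so they save very little. Even for triangles, Fox's form of the removal lemma \cite{Fox} yields only a factor $\exp(-\Omega(\log^* n))$. Mirzaei and Suk \cite{MS} conjectured that forbidding any fixed configuration saves a power of $n$. Balko and Frankl \cite{BF} refuted this using configurations that have no rational coordinates, but the conjecture remains open for the triangle.

A \textit{$k$-fan} consists of a point $p\in P$, a line $\ell\in L$ missing $p$, and $k$ lines of $L$ through $p$, the \textit{spokes}, each meeting $\ell$ in a point of $P$. Thus a $2$-fan is a triangle. Suk and Tomon \cite{ST} conjectured that for every fixed $k\geq 3$, forbidding $k$-fans also gives $o(n^{4/3})$ incidences (see \cite{BMP}). The case $k=3$ is listed as open in \cite{BF}. We prove the following.

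\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. For every $\gamma>0$ there exists $n_0$ such that if an arrangement $(P,L)$ of $m$ points and $n\geq n_0$ lines satisfies $n^{1/2+\gamma}\leq m\leq n^{2-\gamma}$ and
\[
|I(P,L)|\geq (mn)^{2/3}\exp\left(-(\log n)^c\right),
\]
then $(P,L)$ contains a $k$-fan with $k\geq \exp((\log n)^c)$.
\end{theorem}

\begin{corollary}\label{cor}
If $n$ is large and $2\leq k\leq \exp((\log n)^c)$, then $n$ points and $n$ lines without a $k$-fan have fewer than $n^{4/3}\exp(-(\log n)^c)$ incidences. In particular, this holds for triangle-free arrangements.
\end{corollary}

\noindent The corollary falls short of the conjectured power saving, and it says nothing about cliques with $k\geq 4$. On the other hand, the size of the fan in Theorem~\ref{main} is of the right type. The following example comes from the divisor argument of Suk and Tomon \cite{ST}.

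\begin{proposition}\label{example}
There are arrangements of $n$ points and $n$ lines with $\Omega(n^{4/3})$ incidences in which every fan has at most $\exp(O(\log n/\log\log n))$ spokes.
\end{proposition}

Our proof of Theorem~\ref{main} does not use the regularity method. We first choose weights on the points and lines that maximize a normalized count of incidences. These weights satisfy the $L^{3/2}\to L^3$ inequality of the Radon transform (see \cite{Christ}) with constant $1+o(1)$. Every drawing of the arrangement in $\mathbb{CP}^2$ turns out to give equality to second order. The third- and fourth-order terms then show that drawings are rigid and nearly orthogonal to each other. This bounds the number of Galois conjugates of a counterexample. Finally, we show that its reductions modulo many primes behave like independent finite projective planes, and that each prime doubles the size of the fan we can find.

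Rigidity of extremal arrangements was first studied by Currier, Solymosi, and Yu \cite{CSY}, using the matrix scaling bounds of \cite{DGOS}. They bound the dimension of the space of drawings, whereas we need to count the drawings. Our last step is modeled on the combinatorial large sieve of Croot, Mao, Pohoata, Sheffer, and Yip \cite{CMPSY}, which exploits congruences that split into branches modulo many primes.

Section~\ref{sec_pre} collects the tools we need. In Section~\ref{sec_main}, we deduce Theorem~\ref{main} from two propositions, which are proved in Sections~\ref{sec_field} and~\ref{sec_primes}. Section~\ref{sec_example} contains the proof of Proposition~\ref{example}, and Section~\ref{sec_remark} lists some open problems. All logarithms are natural.

\section{Preliminaries}\label{sec_pre}

We write $\HH$ for Shannon entropy and $\II$ for mutual information. We use the inequalities of Pinsker and Fano, and the fact that two distributions on $N$ elements at total variation distance $\epsilon\leq 1/2$ have entropies within $O(\epsilon\log(N/\epsilon))$ of each other. For random variables $U,V$ in an abelian group, the \textit{Ruzsa distance} is
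\[
d(U;V)=\HH(U'-V')-\tfrac12\HH(U)-\tfrac12\HH(V)\geq 0,
\]
where $U',V'$ are independent copies of $U,V$. Green, Manners, and Tao \cite[Proposition~1.3]{GMT} proved that there is an absolute $\epsilon_0>0$ such that if $d(U;V)\leq\epsilon_0$, then $d(U;U_\Gamma)\leq 12\,d(U;V)$ for the uniform variable $U_\Gamma$ on some finite subgroup $\Gamma$. We need the following consequence.

\begin{lemma}\label{coprime}
Let $U=(U_1,\dots,U_j)$ and $V$ take values in a product of $j$ finite abelian groups of pairwise coprime orders. If $d=d(U;V)\leq\epsilon_0$, then $\sum_i\HH(U_i)\leq \HH(U)+24(j+1)d$.
\end{lemma}
\begin{proof}
By coprimality, the subgroup $\Gamma$ above is a product $\prod_i\Gamma_i$. For independent $U$ and $U_\Gamma$, the quantity $\HH(U-U_\Gamma)=\log|\Gamma|+\HH(U\bmod\Gamma)$ is at least each of $\HH(U)$ and $\log|\Gamma|$, and exceeds their mean by at most $12d$. Hence $\HH(U\bmod \Gamma)\leq 24d$ and $\log|\Gamma|\leq\HH(U)+24d$. Now sum the inequalities $\HH(U_i)\leq\log|\Gamma_i|+\HH(U\bmod\Gamma)$.
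\end{proof}

The next lemma is a special case of the incidence bound of Stevens and de Zeeuw.

\begin{lemma}[Theorem~3 in \cite{SdZ}]\label{sdz}
In the projective plane over a field of characteristic $q>0$, any $N$ points and $N$ lines with $N\leq q^{4/3}$ have $O(N^{22/15})$ incidences.
\end{lemma}

We also need the radial isotropic position (see \cite{Forster}) and its $q$-adic version.

\begin{lemma}\label{balance}
Let $\mathbb{K}$ be $\mathbb{C}$ or a finite extension of $\mathbb{Q}_q$, and give $\mathbb{K}^d$ the Euclidean norm or the maximum norm respectively. Let $x$ be a random nonzero vector with $\Pr[x\in U]<\dim U/d$ for all subspaces $0\neq U\neq \mathbb{K}^d$. After a linear change of coordinates, and after scaling $x$ to norm $1$, the following holds. If $\mathbb{K}=\mathbb{C}$, then $\E xx^*=\Id/d$. Otherwise, the reduction of $x$ lies in any given subspace $U$ over the residue field with probability at most $\dim U/d$.
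\end{lemma}
\begin{proof}
Consider $\Theta(g)=\E\log(|gx|/|x|)-\frac1d\log|\det g|$ on $GL_d(\mathbb{K})$. Write $g=u\operatorname{diag}(s_1,\dots,s_d)u'$, where $u,u'$ are isometries and $|s_1|\geq\dots\geq|s_d|$. By compactness there is $\epsilon>0$ such that, for all $u'$ and $i<d$, the first $i$ coordinates of $u'x$ have norm at least $\epsilon|x|$ with probability at least $i/d+\epsilon$. Summation by parts gives $\Theta(g)\geq\epsilon\log|s_1/s_d|+\log\epsilon$. So $\Theta$ has a minimum, and we change coordinates to put it at $\Id$. Over $\mathbb{C}$, differentiate at the minimum. In the other case, choose a basis of the unit ball adapted to $U$, and compare with the matrix that divides the coordinates outside $U$ by a uniformizer.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec_main}

Let $C$ be a large absolute constant and $c=1/(2C+2)$. Suppose that the theorem fails for some $\gamma$, and fix a sequence of counterexamples with $n\to\infty$. Asymptotic statements are meant along a fixed nonprincipal ultrafilter. Put
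\[
t=(\log n)^c\quad\text{and}\quad T=t^C,\quad\text{so that}\quad tT^2=o(\log n).
\]
A quantity is \textit{negligible} if it is $O(t^aT^{-b})$ for absolute constants $a,b>0$ that do not depend on $C$. We write $A\approx B$ if $A-B$ is negligible. Only finitely many such estimates occur, and we take $C$ so large that all of them are $o(1)$. By Tarski's theorem, we may redraw each arrangement with algebraic coordinates and the same incidences.

A \textit{path} is a sequence $(p_1,\ell_1,p_2,\ell_2)$ in which consecutive terms form an incidence. It is \textit{proper} if $p_1\neq p_2$ and $\ell_1\neq\ell_2$. The proper paths with given ends $p_1,\ell_2$ form a fan, so there are fewer than $e^t$ of them. Hence a random path that is improper with probability $n^{-\Omega(1)}$ satisfies
\begin{equation}\label{moore}
\HH(p_1,\ell_1,p_2,\ell_2)\leq \HH(p_1,\ell_2)+t+o(1).
\end{equation}

Let $\mu$ be a probability distribution on $I(P,L)$, and let $(p,\ell)$ be a random incidence with this law. Norms $\|\cdot\|_r$ refer to $\mu$. For a random variable $X$, we write $\mu(X)$ and $\mu(X\mid\ell)$ for the probability and the conditional probability of the value taken by $X$. We call $\mu$ \textit{good} if the following hold.
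\begin{itemize}
\item[(G1)] $H_0:=\HH(p,\ell)+\HH(p\mid\ell)+\HH(\ell\mid p)\geq \HH(p)+\HH(\ell)-3t-o(1)$.
\item[(G2)] Both $\sum_\ell\max_p\mu(p,\ell)$ and $\sum_p\max_\ell\mu(p,\ell)$ are at most $n^{-\Omega(1)}$.
\item[(G3)] For all $f:P\to[0,1]$ and $g:L\to[0,1]$,
\[
\E f(p)g(\ell)\leq(1+O(1/T))\|f\|_{3/2}\|g\|_{3/2}+e^{-\Omega(T)}.
\]
\end{itemize}
These conditions survive conditioning on an event of probability $1-e^{-\Omega(T)}$. Also, (G2) implies that the points on any one line have total measure $n^{-\Omega(1)}$.

\begin{lemma}\label{goodexists}
There is a good distribution.
\end{lemma}
\begin{proof}
For nonzero $f:P\to[0,\infty)$, let $|f|=(\sum_p f(p)^{3/2})^{2/3}$ and $M(f)=\log(m^{2/3}\max f/|f|)\geq 0$. Define $|g|$ and $M(g)$ for $g:L\to[0,\infty)$ in the same way, with $n$ in place of $m$. Let $I(f,g)$ be the sum of $f(p)g(\ell)$ over all incidences. Call $(f,g)$ \textit{admissible} if $M(f),M(g)\leq 3tT^2$. By H\"older's inequality and the range of $m$, an admissible pair satisfies
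\begin{equation}\label{stars}
\max f\cdot\sum g+\max g\cdot\sum f\leq n^{-\gamma/4}|f||g|.
\end{equation}
If $f_1\geq f_2\geq\cdots$ are the values of $f$, then $\int_0^\infty|\{f>s\}|^{2/3}ds\leq\sum_i f_ii^{-1/3}=O((\log n)^{1/3})|f|$. So integrating \eqref{st} over the level sets of $f$ and $g$ gives $I(f,g)=O(\log n)|f||g|$ for admissible pairs.

Let $\eta=T^{-2}$, and choose an admissible pair with $|f|=|g|=1$ that maximizes
\[
\log\frac{I(f,g)}{|f||g|}-\eta M(f)-\eta M(g).
\]
Constant functions give a value of at least $-t$. Therefore $I(f,g)\geq e^{-t}$ and $M(f),M(g)\leq 2tT^2$. Define $\mu(p,\ell)=f(p)g(\ell)/I(f,g)$, and consider the probability distributions $\alpha=f^{3/2}$ and $\beta=g^{3/2}$.

Condition (G2) follows from \eqref{stars}. Since $\HH(p)\leq-\E\log\alpha(p)$ and $\HH(\ell)\leq-\E\log\beta(\ell)$, we have
\[
\HH(p,\ell)=\log I(f,g)-\E\log f-\E\log g\geq -t+\tfrac23\left(\HH(p)+\HH(\ell)\right),
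\]
which is (G1). Decreasing a single value of $f$ or $g$ cannot increase our objective. Differentiating gives $\mu(p)\geq(1-\eta)\alpha(p)$ and $\mu(\ell)\geq(1-\eta)\beta(\ell)$ for all $p$ and $\ell$. Finally, if $u,w$ take values in $[e^{-T},2]$, then $(fu,gw)$ is admissible, and maximality gives
\[
\E u(p)w(\ell)\leq e^{2\eta(T+1)}\|u\|_{L^{3/2}(\alpha)}\|w\|_{L^{3/2}(\beta)}\leq(1+O(1/T))\|u\|_{3/2}\|w\|_{3/2}.
\]
Adding $e^{-T}$ to the two functions in (G3) reduces it to this inequality.
\end{proof}

The main work goes into the next two propositions.

\begin{proposition}\label{field}
There is a good distribution whose points and lines are defined, in suitable projective coordinates, over a number field of degree at most $t^6$.
\end{proposition}

\begin{proposition}\label{primes}
Let $\mu$ be as in Proposition~\ref{field}, and let $Q$ be a set of $\lceil 10t\rceil$ primes in $[e^t,2e^t]$. For each $q\in Q$ there are a function $X_q$ of $p$ and a function $Y_q$ of $\ell$, each with at most $\exp(O(t^7))$ values, such that the following hold. Here $X_S=(X_q)_{q\in S}$, $Y_S=(Y_q)_{q\in S}$, and $h_q=\HH(X_q)/2$.
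\begin{itemize}
\item[(i)] $\E\mu(X_q\mid\ell)\approx 0$ and $\HH(X_q,Y_q)\approx 3h_q$ for all $q\in Q$.
\item[(ii)] $\HH(X_S)\approx\HH(Y_S)\approx 2\HH(X_S\mid\ell)\approx 2\HH(Y_S\mid p)\approx 2\sum_{q\in S}h_q$ for all $S\subset Q$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\mu$ and $Q$ as above, and let $h=\sum_{q\in Q}h_q$. Choose $S\subset Q$ uniformly at random, and independently choose $(p_2,\ell_1)$ with law $\mu$. Given these, make two independent choices. Choose $p_1$ with the law of $p$ conditioned on $\ell=\ell_1$ and $X_S=X_S(p_2)$. Choose $\ell_2$ with the law of $\ell$ conditioned on $p=p_2$ and $Y_{Q\setminus S}=Y_{Q\setminus S}(\ell_1)$.

For each value of $S$, all three incidences of the resulting path $\pi=(p_1,\ell_1,p_2,\ell_2)$ have law $\mu$. Moreover,
\[
\Pr[p_1=p_2]\leq \exp(O(t^8))\sum_\ell\max_p\mu(p,\ell)\leq n^{-\Omega(1)},
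\]
and similarly for $\ell_1=\ell_2$. So \eqref{moore} applies.

For a fixed $S$, the path has entropy $H_0-\HH(X_S\mid\ell)-\HH(Y_{Q\setminus S}\mid p)\approx H_0-h$. If $q\in S$, then $X_q(p_1)=X_q(p_2)$. If $q\notin S$, then (ii) gives $\II(X_q;X_S\mid\ell)\approx0$, so by Pinsker's inequality and (i), the event $X_q(p_1)=X_q(p_2)$ has negligible probability. Thus $\pi$ determines $S$ except with negligible probability. By Fano's inequality and (G1),
\begin{equation}\label{lowerpath}
\HH(\pi)\geq \HH(p)+\HH(\ell)-h-3t+|Q|\log 2-o(1).
\end{equation}

On the other hand, the pair $(X_q(p_1),Y_q(\ell_2))$ equals $(X_q(p_2),Y_q(\ell_2))$ if $q\in S$, and equals $(X_q(p_1),Y_q(\ell_1))$ if $q\notin S$. In both cases it has the law of $(X_q,Y_q)$. Therefore
\[
\II(p_1;\ell_2)\geq\HH(X_Q)+\HH(Y_Q)-\sum_{q\in Q}\HH(X_q,Y_q)\approx h,
\]
and \eqref{moore} gives $\HH(\pi)\leq\HH(p)+\HH(\ell)-h+t+o(1)$. Comparing with \eqref{lowerpath}, we get $10t\log 2\leq 4t+o(1)$, a contradiction.
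\end{proof}

\section{Proof of Proposition~\ref{field}}\label{sec_field}

The lemmas in this section hold for every good $\mu$. Each statement has a dual, with points and lines interchanged, which we use without comment. Let $Wf(\ell)=\E[f(p)\mid\ell]$ and $Wg(p)=\E[g(\ell)\mid p]$. Taking $g=(Wf)^2$ in (G3) gives
\begin{equation}\label{hyper}
\|Wf\|_3\leq(1+O(1/T))\|f\|_{3/2}+e^{-\Omega(T)}\quad\text{for }0\leq f\leq 1.
\end{equation}
We shall use the expansion
\begin{equation}\label{taylor}
|1+u|^{3/2}=1+\tfrac32u+\tfrac38u^2-\tfrac1{16}u^3+O(u^4),
\end{equation}
valid for all real $u$. Applying (G3) to $(1+sf)/2$ and $(1+2sWf)/2$ with $s=T^{-1/3}$, we obtain
\begin{equation}\label{gap}
\|Wf\|_2^2\leq\tfrac14\|f\|_2^2+O(T^{-1/3})\quad\text{if }|f|\leq1\text{ and }\E f=0.
\end{equation}

The \textit{limit space} is the ultraproduct of the sets $I(P,L)$ with the Loeb measure of $\mu$ (see \cite{ES}). A \textit{point function} on it is a Loeb measurable function of $p$, and a \textit{line function} is defined similarly. A bounded point function agrees almost everywhere with the standard part of a bounded internal one, and $W$ commutes with taking standard parts. Hence in the limit space,
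\begin{equation}\label{exact}
\E fg\leq\|f\|_{3/2}\|g\|_{3/2}
\end{equation}
for all point functions $f$ and line functions $g$, and \eqref{gap} holds without error for all $f\in L^2$ of mean zero. The ``fraction of the points of $\ell$ that lie in $A$'' means $W1_A(\ell)$.

\begin{lemma}\label{spread}
Let $A$ be a set of points and $B$ a set of lines in the limit space. Suppose that almost every line in $B$ has at least half of its points in $A$, and almost every point in $A$ has at least half of its lines in $B$. If $\mu(A)<1/8$, then $A$ and $B$ are null.
\end{lemma}
\begin{proof}
By \eqref{exact}, $\mu(B)\leq8\mu(A)^2$ and $\mu(A)\leq8\mu(B)^2$. So $\mu(A)\leq 512\mu(A)^4$.
\end{proof}

A \textit{drawing}, of a finite arrangement or of the limit space, is a pair of measurable functions $x(p),y(\ell)$ with values in the unit sphere of $\mathbb{C}^3$, such that $y^*x=0$ almost surely. Distinct points may have the same image. We associate with it the traceless Hermitian matrices
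\[
\Phi=xx^*-\Id/3\quad\text{and}\quad\Psi=yy^*-\Id/3,
\]
and we call it \textit{balanced} if $\E\Phi=0$. Matrices carry the Frobenius norm and inner product.

\begin{lemma}\label{eigen}
A balanced drawing satisfies $\|W\Phi+\Psi/2\|_2\approx0$ and $\|W\Psi+\Phi/2\|_2\approx0$. In the limit space both norms vanish, that is,
\begin{equation}\label{iso}
\E[xx^*\mid\ell]=\tfrac12(\Id-yy^*)\quad\text{and}\quad\E[yy^*\mid p]=\tfrac12(\Id-xx^*).
\end{equation}
\end{lemma}
\begin{proof}
We have $|\Phi|^2=|\Psi|^2=2/3$ and $\langle\Phi,\Psi\rangle=-1/3$ on every incidence. By \eqref{gap},
\[
\|W\Phi+\Psi/2\|_2^2\leq\tfrac16-\tfrac13+\tfrac16+O(T^{-1/3}).
\]
It follows that $\E\Psi\approx0$, so the same computation applies to $W\Psi$.
\end{proof}

By \eqref{iso}, almost no line has more than half of its points drawn at one position. A \textit{flex} of a drawing is a pair of measurable functions $\dot x(p)\perp x(p)$ and $\dot y(\ell)\perp y(\ell)$, with values in $\mathbb{C}^3$, such that $y^*\dot x+\dot y^*x=0$ almost surely. It is \textit{trivial} if $\dot x=(\Id-xx^*)Ax$ and $\dot y=-(\Id-yy^*)A^*y$ for a constant matrix $A$.

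\begin{lemma}\label{flex}
Every flex of a balanced drawing of the limit space is trivial.
\end{lemma}
\begin{proof}
First we check that all moments of the flex are finite. By \eqref{iso}, at least a third of the points of $\ell$ satisfy $|\dot y^*x|\geq|\dot y|/2$, and hence $|\dot x|\geq|\dot y|/2$. Let $\varphi(\lambda)$ be the larger of $\Pr[|\dot x|>\lambda]$ and $\Pr[|\dot y|>\lambda]$. Then \eqref{exact} gives $\varphi(2\lambda)\leq27\varphi(\lambda)^2$. Since $\varphi\to0$, it decays faster than any power.

Subtract the trivial flex whose first component is closest to $\dot x$ in $L^2$. Then $\phi=\dot xx^*$ has mean zero. Put $\psi=y\dot y^*$ and $u=y^*\dot x=-\dot y^*x$. By \eqref{iso}, $\E|u|^2=\frac12\|\phi\|_2^2=\frac12\|\psi\|_2^2$, while $\tr(\psi^*\phi)=-|u|^2$. As in Lemma~\ref{eigen}, it follows that $W\phi=-\psi/2$ and $W\psi=-\phi/2$.

Now let $f,g$ be real functions with finite moments such that $Wf=-g/2$ and $Wg=-f/2$. They have mean zero and a common variance $v$. Applying \eqref{exact} to $1+sf$ and $1-sg$, and using \eqref{taylor}, we get
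\[
1+\frac{s^2v}{2}\leq 1+\frac{s^2v}{2}-\frac{s^3}{24}\left(\E f^3-\E g^3\right)+O(s^4)
\]
for small $s$ of either sign. Thus $\E f^3=\E g^3$. Such pairs $(f,g)$ form a vector space, so by polarization $\E f_1f_2f_3=\E g_1g_2g_3$ for any three of them. We apply this to the real and imaginary parts of the entries of $(\phi,\psi)$ and $(\Phi,\Psi)$, and obtain
\[
\E\tr(\phi^*\phi\,\Phi)=\E\tr(\psi^*\psi\,\Psi).
\]
Since $\phi^*\phi=|\dot x|^2xx^*$, the left side is $\frac23\E|\dot x|^2$. Since $\psi^*\psi=\dot y\dot y^*$ and $\dot y\perp y$, the right side is $-\frac13\E|\dot y|^2$. Hence $\dot x=\dot y=0$.
\end{proof}

The next lemma comes from the fourth-order term of (G3), and is stated for the finite arrangements.

\begin{lemma}\label{shell}
Let $N\leq t^7$, and let $\vf(p),\vg(\ell)\in\mathbb{R}^N$ have coordinates of size $O(1)$. Suppose that $\E\vf=0$, $\|W\vf-\vg/2\|_2\approx0$, and $\|W\vg-\vf/2\|_2\approx0$. Let $G=\E\vf\vf^\top$. Then every real symmetric matrix $B$ satisfies
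\[
\Var(\vf^\top B\vf)=O\left(\tr\left((B(G+\Id))^2\right)\right).
\]
\end{lemma}
\begin{proof}
Let $\xi$ be a unit vector, $f=\xi^\top\vf$, and $g=\xi^\top\vg$. The hypothesis gives $\E g\approx0$ and $\Var f\approx\Var g\approx\frac13\Var(f+g)$. For $|s|\leq N^{-1/2}$, (G3) implies
\[
\log\E e^{s(f+g)}\leq\tfrac23\log\E e^{3sf/2}+\tfrac23\log\E e^{3sg/2}+O(1/T).
\]
Add this for $s$ and $-s$, and expand in cumulants. The odd terms cancel, the net coefficient of $s^2$ is negligible, and the remainder after $s^4$ is $O(s^6N^3)$. Taking $s$ to be a small negative power of $T$, we find that the fourth cumulant $\kappa$ satisfies
\begin{equation}\label{cumulant}
\kappa(f+g)\leq\tfrac{27}{8}\left(\kappa(f)+\kappa(g)\right)
\end{equation}
up to a negligible error. For general $\xi$, the error is multiplied by $|\xi|^4$.

Suppose first that $B$ is positive semidefinite with $\tr B^2=1$. We omit negligible errors in this paragraph. Let $\xi$ be a centered Gaussian vector with covariance $B$. For a centered random vector $Z$ with covariance $G_Z$, Wick's formula gives
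\[
\E_\xi\,\kappa(\xi^\top Z)=3\Var(Z^\top BZ)-6\tr((BG_Z)^2).
\]
Let $w_1,w_2,w$ be the values of $Z^\top BZ$ at $Z=\vf$, $\vg$, $\vf+\vg$. These vectors have covariances $G,G,3G$. Averaging \eqref{cumulant} over $\xi$ therefore gives
\[
\Var w\leq\tfrac{27}{8}(\Var w_1+\Var w_2)+\tfrac92\tr((BG)^2).
\]
On the other hand, $\E[w\mid p]=2w_1+Ww_2$ and $\E[w\mid\ell]=2w_2+Ww_1$, so that
\[
0\leq\Var(w-2w_1-2w_2)=\Var w-4(\Var w_1+\Var w_2).
\]
Hence $\Var w_1\leq 8\tr((BG)^2)$.

Restoring the errors and rescaling, we have $\Var w_1\leq8\tr((BG)^2)+\tr B^2\leq8\tr((B(G+\Id))^2)$ for all positive semidefinite $B$. For general $B$, split $(G+\Id)^{1/2}B(G+\Id)^{1/2}$ into its positive and negative parts, and treat the two corresponding parts of $B$ separately.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{field}]
Let $\mu$ be given by Lemma~\ref{goodexists}. The arrangement is defined over a finite Galois extension $F_0\subset\mathbb{C}$ of $\mathbb{Q}$, with group $\mathcal{G}$. Let $\mathcal{H}$ be the set of $\sigma\in\mathcal{G}$ for which there is a projective map $g_\sigma$ such that $g_\sigma\sigma$ fixes a set of points of measure at least $0.9$. Such a set contains four points in general position, so $g_\sigma$ is defined over $F_0$.

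Let $A$ and $B$ be the sets of points and lines moved by $g_\sigma\sigma$. A line in $B$ contains at most one point outside $A$, and dually. By (G2), both $\mu(A)$ and $\mu(B)$ are within $n^{-\Omega(1)}$ of $\mu(A\times B)$. Then (G3) gives $\mu(A)\leq(1+o(1))\mu(A)^{4/3}+e^{-\Omega(T)}$, and so $\mu(A)\leq e^{-\Omega(T)}$. It follows that $g_\sigma$ is unique, that $\mathcal{H}$ is a subgroup, and that $\sigma\mapsto g_\sigma\sigma$ is an action of $\mathcal{H}$.

A point that is not fixed by this action is moved by at least half of $\mathcal{H}$, so these points have measure $e^{-\Omega(T)}$. Choose coordinates in which four fixed points form the standard frame. Then every $g_\sigma$ is the identity, and the fixed points are defined over $F=F_0^{\mathcal{H}}$. A line that is not defined over $F$ contains at most one of them. By (G2), a random incidence is defined over $F$ with probability $1-e^{-\Omega(T)}$, and conditioning on this event leaves $\mu$ good. It remains to show that $D=[\mathcal{G}:\mathcal{H}]\leq t^6$.

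Choose one $\sigma$ from each left coset of $\mathcal{H}$, and make the conjugate arrangement $\sigma(P,L)$ balanced using Lemma~\ref{balance}. This gives drawings with matrices $(\Phi_i,\Psi_i)$ for $1\leq i\leq D$. By the definition of $\mathcal{H}$, no projective map makes two of them agree on a set of points of measure $0.9$. Regard $\Phi_i$ as a vector in $\mathbb{R}^8$, and let $G_{ij}=\E\Phi_i\Phi_j^\top$.

\begin{claim}\label{separated}
We have $\min_{i\neq j}\|\Phi_i-\Phi_j\|_2=\Omega(1)$.
\end{claim}
\begin{proof}
Suppose that two of the drawings, $(x,y)$ and $(x',y')$, are at distance $o(1)$. For $g\in GL_3(\mathbb{C})$, let $\delta(g)$ be the least $\delta$ such that the angle between the complex lines spanned by $x$ and $gx'$ has tangent at most $\delta$ with probability at least $0.9$. This is a positive continuous function, and $\delta(\Id)=o(1)$. Choose $g$ with $|g-\Id|\leq1/2$ that minimizes $\delta(g)+\delta(\Id)^{1/2}|g-\Id|$. Then $\delta=\delta(g)$ and $|g-\Id|$ are $o(1)$.

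Up to scalars, write $gx'=x+\delta\dot x$ and $(g^*)^{-1}y'=y+\delta\dot y$ with $\dot x\perp x$ and $\dot y\perp y$, allowing infinite values. In the limit space, $\dot x$ is finite on a set of measure at least $0.9$. If it is finite on more than half of the points of $\ell$, then by \eqref{iso} two of these points are at a non-infinitesimal angle, and so $\dot y(\ell)$ is finite. The dual statement also holds. By Lemma~\ref{spread}, $\dot x$ and $\dot y$ are finite almost everywhere.

Since $y^*\dot x+\dot y^*x=-\delta\,\dot y^*\dot x$, their standard parts form a flex. By Lemma~\ref{flex} it is trivial, say with matrix $A$. Replacing $g$ by $(\Id-\delta A)g$ makes $\delta(g)$ drop to $o(\delta)$, and increases the second term of our objective by $o(\delta)$. This contradicts minimality.
\end{proof}

\begin{claim}\label{sparse}
For each fixed $\epsilon>0$, we have $\max_i|\{j:|G_{ij}|\geq\epsilon\}|=O(1)$.
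\end{claim}
\begin{proof}
Otherwise the limit space contains a drawing $\Phi_0$ and infinitely many others $\Phi_1,\Phi_2,\dots$ from our list with $|G_{0j}|\geq\epsilon$. Pass to a subsequence that converges weakly in $L^2$ to some $K$. Then $K\neq0$. Passing to a further subsequence, we may assume that $R_j=\Phi_j-K$ satisfies $|\E R_iR_j^\top|\leq2^{-j}$ for $i<j$. In particular, the averages $\bar\Phi=\frac1N\sum_{j\leq N}\Phi_j$ converge to $K$ in $L^2$.

For fixed $N$, apply Lemma~\ref{shell} to $\vf=(\Phi_j-\bar\Phi)_{j\leq N}$ and the corresponding $\vg=(\bar\Psi-\Psi_j)_{j\leq N}$, and take standard parts. The covariance of $\vf$ is a compression of that of $(R_j)_{j\leq N}$, so its squared Frobenius norm is $O(N)$. Each real coordinate of the matrix
\[
\frac1N\sum_{j\leq N}(\Phi_j-\bar\Phi)^2=(\bar\Phi+\Id/3)-(\bar\Phi+\Id/3)^2
\]
has the form $\vf^\top B\vf$, where $B$ is block diagonal with blocks of size $O(1/N)$. Its variance is therefore $O(1/N)$. Letting $N\to\infty$, we see that $\rho=K+\Id/3$ satisfies $\rho-\rho^2=\Gamma$ almost surely, for a constant matrix $\Gamma$.

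The matrix $\rho$ is positive semidefinite, with trace $1$ and mean $\Id/3$. Hence $0\preceq\Gamma\preceq\frac29\Id$, and the eigenvalues of $\Gamma$ are $a_i(1-a_i)$ for some $0\leq a_1\leq a_2\leq a_3\leq1/3$. The matrix $\rho$ commutes with $\Gamma$, and its corresponding eigenvalues are $a_i$ or $1-a_i$. If $a_1=1/3$, the trace condition forces $K=0$. So $a_1<1/3$, and since $\E\rho=\Id/3$, the eigenvalue $1-a_1$ occurs with positive probability. The trace condition now gives $a_2+a_3\leq a_1$, so $\Gamma=0$.

Thus $\rho$ is a projection of rank one, and $\|K\|_2=\|\Phi_j\|_2$. So $\Phi_j\to K$ in $L^2$, which contradicts Claim~\ref{separated}.
\end{proof}

Now suppose that $D\geq N:=\lceil t^6\rceil$. Let $\vf=(\Phi_i)_{i\leq N}$ and $\vg=(-\Psi_i)_{i\leq N}$, and let $G=(G_{ij})_{i,j\leq N}$. Since $\Phi_i^2=\frac13\Phi_i+\frac29\Id$, any vector $a=(A_i)_{i\leq N}$ of traceless Hermitian matrices satisfies
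\[
a^\top\vf=3\sum_i\tr(A_i\Phi_i^2)=\vf^\top B_a\vf,
\]
where $B_a$ is block diagonal and its $i$th block is a fixed linear function of $A_i$. By Lemma~\ref{shell}, $G\preceq G'$ for a symmetric matrix $G'$ with blocks $|G'_{ii}|=O(1)$ and $|G'_{ij}|=O(|G_{ij}|^2)$ for $i\neq j$. Therefore
\[
\sum_{i,j}|G_{ij}|^2=\tr G^2\leq\tr(GG')=O\Big(N+\sum_{i,j}|G_{ij}|^3\Big).
\]
For a small constant $\epsilon$, the terms with $|G_{ij}|<\epsilon$ can be absorbed into the left side. By Claim~\ref{sparse} there are $O(N)$ other terms. Hence $\tr G^2=O(N)$, and the operator norm of $G$ is $O(N^{1/2})$.

We finish with a level-one argument, as in the analysis of Boolean functions \cite{OD}. Choose an odd $r$ with $N^{1/5}\leq2^r\leq4N^{1/5}$, and let $\tilde\vg=(2W)^r\vf$. By Lemma~\ref{eigen}, $\|\tilde\vg-\vg\|_2\approx0$. If $|u|\leq N$ and $w\geq1$, then Jensen's inequality and \eqref{hyper} give
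\[
\|Wu\|_{3w}^w\leq\|W|u|^w\|_3\leq2\|u\|_{3w/2}^w+e^{-\Omega(T)}N^w.
\]
Using this with $w=2^{i+1}/3$ for $i=1,\dots,r$, we get $\|W^ru\|_{2^{r+1}}=O(\|u\|_2+1)$. For a fixed point $p_1$, take $u=\vf(p_1)^\top\vf$. Then $\|u\|_2=O(N^{3/4})$, and so $\|\vf(p_1)^\top\tilde\vg\|_{2^{r+1}}=O(N^{19/20})$. By Markov's inequality, the event
\[
\mathcal{E}=\left\{|\vf(p_1)^\top\tilde\vg(\ell_2)|\geq N/50\right\}
\]
has probability at most $\exp(-N^{1/5})$ when $p_1$ and $\ell_2$ are independent.

Now let $(p_1,\ell_1,p_2,\ell_2)$ be the stationary random walk defined by $\mu$. By Lemma~\ref{eigen}, the variable $\vf(p_1)^\top\vg(\ell_2)$ has mean $N/12+o(1)$, and its absolute value is at most $2N/3$. So it exceeds $N/24$ with probability at least $1/16-o(1)$, and $\Pr[\mathcal{E}]\geq1/20$. Consequently
\[
\II(p_1;\ell_2)\geq N^{1/5}/20-1\geq t^{6/5}/20-1.
\]
However, this walk has entropy $H_0$, and by (G2) it is improper with probability $n^{-\Omega(1)}$. So \eqref{moore} and (G1) give $\II(p_1;\ell_2)\leq4t+o(1)$, a contradiction.
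\end{proof}

\section{Proof of Proposition~\ref{primes}}\label{sec_primes}

Let $\mu$ be good and defined over a field $F$ of degree at most $t^6$. For each $q\in Q$, complete $F$ at a prime above $q$, and denote the residue field by $\Bbbk_q$. Choose coordinates over the completion by applying Lemma~\ref{balance} to the random point $p$. Let $X_q$ and $Y_q$ be the reductions of $p$ and $\ell$ in these coordinates. They are an incident point and line in $\mathbb{P}^2(\Bbbk_q)$, and $\log|\Bbbk_q|=O(t^7)$. We first show that these reductions are spread out, and then that they are independent.

An \textit{atom} of a function on the limit space is a value taken with positive probability. There are at most countably many atoms.

\begin{lemma}\label{atoms}
Let $\zeta(p)$ and $\zeta'(\ell)$ be internal functions, defined on internal sets. For almost every incidence with $\zeta(p)=\zeta'(\ell)$, the common value is an atom of both.
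\end{lemma}
\begin{proof}
Fix $\epsilon>0$. Split the values that $\zeta$ takes with probability at most $\epsilon$ into finitely many internal groups, of probabilities $a_i\leq2\epsilon$. Let $b_i$ be the probability that $\zeta'$ lies in the $i$th group. By \eqref{exact} and H\"older's inequality, the incidences with a common value in one of these groups have measure at most $\sum_i(a_ib_i)^{2/3}\leq(2\epsilon)^{1/3}$. Now let $\epsilon\to0$, and argue symmetrically for $\zeta'$.
\end{proof}

\begin{lemma}\label{diffuse}
Uniformly in $q\in Q$, every value of $X_q$ or $Y_q$ has probability $o(1)$.
\end{lemma}
\begin{proof}
Choose the worst $q$ for each $n$, and drop the subscript. The ultraproduct $\mathcal{O}$ of the valuation rings is henselian, with a uniformizer $\varpi$ and a residue field $\Bbbk$ of characteristic zero. Suppose for contradiction that $X$ or $Y$ has an atom. We shall draw the reduction over $\mathbb{C}$ and produce a nontrivial flex of this drawing.

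\medskip\noindent\textit{Step 1: adjusting the coordinates.} In the limit space, $\Pr[X\in U]\leq\dim U/3$ for every subspace $U\subset\Bbbk^3$. Choose a maximal chain $0=U_0\subset\dots\subset U_s=\Bbbk^3$ of subspaces attaining equality, and a basis of $\mathcal{O}^3$ adapted to it. Adjoin $\varpi^{1/3}$, and multiply the coordinates belonging to $V_i=U_i/U_{i-1}$ by $\varpi^{-(i-1)/3}$. A point whose old reduction was in $U_i\setminus U_{i-1}$ now reduces to its image in $V_i$.

We keep the names $\mathcal{O},\varpi,X,Y$ for the new objects. Now $\Bbbk^3=\bigoplus_iV_i$, each $V_i$ contains $X$ with probability $\dim V_i/3$, and
\begin{equation}\label{stable}
\Pr[X\in U]<\dim U/3\quad\text{whenever }0\neq U\subsetneq V_i.
\end{equation}
There is still an atom: nothing has changed if $s=1$, and otherwise some $V_i$ has dimension one.

\medskip\noindent\textit{Step 2: the structure of the reduction.} Call a point or line \textit{heavy} if its reduction is an atom, and \textit{light} otherwise. Fix an atom $\bar x$ of $X$. Apply Lemma~\ref{atoms} to $Y(\ell)$ and to the line joining $\bar x$ with $X(p)$, defined when $X(p)\neq\bar x$. It shows that the line is heavy in almost every incidence with $\bar x\in Y$ and $X\neq\bar x$. Hence a light line with a positive fraction of heavy points has almost all of its points at a single atom. The dual statement also holds.

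So the indicator of the event that both $p$ and $\ell$ are light is at once a line function and a point function. By \eqref{gap} it is constant, and since there is an atom, it is zero. Thus almost every light line has its points at a single atom of $X$, and almost every light point has its lines at a single atom of $Y$.

\medskip\noindent\textit{Step 3: a complex drawing.} The coordinates of the atoms generate a countable field $\Bbbk_0$, which we embed in $\mathbb{C}$. Draw each heavy point and line at the image of its reduction. Draw each light line as a fixed line through the image of its associated atom. Draw the light points associated with an atom of $Y$ on the image of that atom, with a continuous distribution.

This is a drawing of the limit space. Each point stays in its summand, because a light point in a two-dimensional summand $V_i$ is almost surely associated with the line $V_i$ itself. Condition \eqref{stable} persists over $\mathbb{C}$. Indeed, no subspace defined over $\Bbbk_0$ has gained mass, and any other line carries at most the mass of one atom. Applying Lemma~\ref{balance} in each summand, we make the drawing balanced.

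By \eqref{iso}, almost no line has more than half of its points at one position, and dually. In particular, almost all points and lines are heavy.

\medskip\noindent\textit{Step 4: a flex.} Since $\mathcal{O}$ is henselian and contains $\mathbb{Q}$, it contains a copy of $\Bbbk$. This lifts each atom $\bar x$ to a vector $\hat x$ and each atom $\bar y$ to a covector $\hat y$ over $\mathcal{O}$, preserving incidences. We normalize each atom to have a coordinate equal to $1$. Say that a point or line is \textit{$e$-close} if it agrees with the lift of its reduction modulo $\varpi^e$.

Fix finitely many atoms of $X$ of total mass greater than $0.95$. Let $e$ be the largest nonstandard integer such that, after applying some $g\equiv\Id\pmod\varpi$, the $e$-close points over these atoms have internal measure at least $0.9$. This is an internal condition that holds for $e=1$. It fails for large $e$, when each atom has at most one $e$-close point. So $e$ exists, and we may assume $g=\Id$.

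A heavy line through two $e$-close points with distinct reductions is $e$-close, and dually. By Step~3 and Lemma~\ref{spread}, almost all points and lines are $e$-close. Using the same normalizing coordinates, write
\[
p\equiv\hat x+\varpi^e\dot x\quad\text{and}\quad\ell\equiv\hat y+\varpi^e\dot y\pmod{\varpi^{e+1}},
\]
where $\dot x(p)$ and $\dot y(\ell)$ have entries in $\Bbbk$. Incidence gives $\bar y\dot x=-\dot y\bar x$. For a fixed pair of atoms, the left side is an internal function of $p$ and the right side is an internal function of $\ell$. By Lemma~\ref{atoms}, it takes countably many values outside a null set. Almost every point has lines at two or more atoms with positive conditional probability, and two such values determine $\dot x$. Hence $\dot x$, and likewise $\dot y$, takes countably many values outside a null set.

Enlarge $\Bbbk_0$ to a countable field $\Bbbk_1$ containing these values, and extend the embedding. Pass to the balanced coordinates, scale to unit vectors, and remove from $\dot x$ and $\dot y$ their components along $x$ and $y$. We obtain a flex of our drawing. By Lemma~\ref{flex}, there is a complex matrix $A$ such that $\dot x-A\bar x$ is almost surely a multiple of $\bar x$. These are linear conditions on $A$ with coefficients in $\Bbbk_1$, so we may take $A$ over $\Bbbk_1$ and lift it to $\mathcal{O}$. Applying $\Id-\varpi^eA$ makes almost every point $(e+1)$-close, contrary to the choice of $e$.
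\end{proof}

We return to the finite arrangements and make Lemma~\ref{diffuse} quantitative.

\begin{lemma}\label{tests}
Let $X$ be a function of $p$ with at most $\exp(O(t^8))$ values, and let $Y$ be any function of $\ell$. Then $\Pr[\mu(X\mid Y)^2>\lambda\mu(X)]=O(1/\lambda)$ for $1\leq\lambda\leq T$. Moreover, $\HH(X)\leq2\HH(X\mid\ell)$ up to a negligible error.
\end{lemma}
\begin{proof}
The values of $X$ with probability less than $\exp(-\sqrt T)$ contribute at most $\exp(-\sqrt T/2)$ to both the probability and the entropy. For any other value $x$, \eqref{hyper} and Jensen's inequality give $\E\mu(x\mid Y)^3\leq(1+O(1/T))\mu(x)^2$. Summing over these values, we see that $R=\mu(X\mid Y)^2/\mu(X)$ has integral at most $1+O(1/T)$ over them. The first assertion follows by Markov's inequality. The second follows from $\log R\leq R-1$ with $Y=\ell$.
\end{proof}

\begin{lemma}\label{collisions}
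For all $q\in Q$, both $\E\mu(X_q\mid\ell)$ and $\E\mu(Y_q\mid p)$ are $O(1/T)$.
\end{lemma}
\begin{proof}
We drop the subscript $q$. Let $1\leq\lambda\leq T$, and let $X,X'$ be conditionally independent copies given $Y$. Two distinct points determine $Y$. Hence, outside an event of probability $1/\lambda$, either $X=X'$ or the probability $\mu(X\mid Y)\mu(Y\mid X')\mu(X')$ of the triple is at least $\mu(X)\mu(X')/\lambda$. By Lemma~\ref{tests} and its dual, $\mu(X\mid Y)\mu(Y\mid X')\leq\lambda\sqrt{\mu(X)\mu(Y)}$ outside an event of probability $O(1/\lambda)$. Together these bounds give $\mu(X)\leq\lambda^4\mu(Y)$. If $\mu(X\mid Y)\leq1/2$, then $X'\neq X$ with conditional probability at least $1/2$. So all incidences outside a set of measure $O(1/\lambda)$ satisfy
\begin{equation}\label{typical}
\mu(X\mid Y)^2\leq\lambda\mu(X),\qquad\text{and}\qquad\mu(X\mid Y)\leq\tfrac12\implies\mu(X)\leq\lambda^4\mu(Y),
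\end{equation}
together with the dual statements.

Let $\varphi(\tau)$ be the larger of $\Pr[\mu(X)\geq\tau]$ and $\Pr[\mu(Y)\geq\tau]$. We claim that
\begin{equation}\label{recursion}
\varphi(\lambda^4\tau)\leq\tfrac12\varphi(\tau)+O(1/\lambda)\quad\text{if }\varphi(\tau)\leq10^{-4}.
\end{equation}
Let $A=\{\mu(X)\geq\lambda^4\tau\}$ and $B=\{\mu(Y)\geq\tau\}\cup\{\mu(A\mid Y)>1/2\}$. Then $\mu(A)\leq\varphi(\tau)$ and $\mu(B)\leq3\varphi(\tau)$. An incidence satisfying \eqref{typical} with its point in $A$ has its line in $B$. So (G3) gives $\mu(A)\leq2(3\varphi(\tau)^2)^{2/3}+O(1/\lambda)$. This and its dual prove \eqref{recursion}.

Let $\tau_0$ be the largest number with $\varphi(\tau_0)\geq10^{-4}$. By Lemma~\ref{diffuse}, $\tau_0=o(1)$. We show that $\tau_0<1/q$. Suppose not, and assume by duality that $\Pr[\mu(X)\geq\tau_0]\geq10^{-4}$. Take $\lambda$ to be a large constant. A bounded number of applications of \eqref{recursion}, starting from $2\tau_0$, gives $\varphi(C_1\tau_0)\leq10^{-5}$ for a constant $C_1$. So a positive proportion of the incidences satisfy \eqref{typical} together with $\tau_0\leq\mu(X)<C_1\tau_0$ and $\mu(Y)<C_1\tau_0$. For these incidences, \eqref{typical} gives $\mu(X\mid Y)=O(\tau_0^{1/2})$, and therefore $\mu(Y)\geq\tau_0/\lambda^4$ and $\mu(X,Y)=O(\tau_0^{3/2})$. Their reductions thus form $\Omega(\tau_0^{-3/2})$ distinct incidences between $O(1/\tau_0)$ points and lines in $\mathbb{P}^2(\Bbbk_q)$. This contradicts Lemma~\ref{sdz}.

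Now apply \eqref{recursion} $\lceil\log T/\log 2\rceil$ times with $\lambda=T$, starting from $\tau=1/q$. Since $q\geq e^t$ and $\log T=O(\log t)$, we get $\varphi(q^{-1/2})=O(1/T)$. By Lemma~\ref{tests}, $\mu(X\mid\ell)\leq T^{1/2}q^{-1/4}$ outside a set of measure $O(1/T)$. The lemma follows from this and its dual.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{primes}]
Fix $S\subset Q$, and write $X=X_S$, $Y=Y_S$, and $h(S)=\HH(X)/2$. These variables have at most $\exp(O(t^8))$ values, so events of negligible probability affect their entropies negligibly.

Let $X,X'$ be conditionally independent given $Y$, and let $Y,Y'$ be conditionally independent given $X$. By Lemma~\ref{collisions} and Jensen's inequality, $X$ and $X'$ differ at every prime of $S$, except with negligible probability. When they do, they determine $Y$. Hence
\[
\HH(Y)+2\HH(X\mid Y)=\HH(X,X',Y)\approx2\HH(X)-\II(X;X').
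\]
Adding the dual identity, we obtain
\[
\II(X;X')+\II(Y;Y')+\left[2\HH(X\mid Y)-\HH(X)\right]+\left[2\HH(Y\mid X)-\HH(Y)\right]\approx0.
\]
By Lemma~\ref{tests}, all four terms are nonnegative up to negligible errors, even if we condition on $\ell$ and $p$ in place of $Y$ and $X$. So each term is negligible, and
\begin{equation}\label{plane}
\HH(X\mid Y)\approx\HH(X\mid\ell)\approx\HH(Y\mid X)\approx\HH(Y\mid p)\approx\tfrac12\HH(Y)\approx h(S).
\end{equation}
Together with Lemma~\ref{collisions}, the case $S=\{q\}$ proves (i). By subadditivity $h(S)\leq\sum_{q\in S}h_q$. To prove (ii), it remains to establish the reverse inequality up to a negligible error.

Let $Z$ have the law of $X$. Given $Z$, let $V_1,V_2,V_3$ be independent with the law of $Y$ conditioned on $X=Z$. Put $\Sigma=(Z,V_1,V_2,V_3)$, and let $V$ be a copy of $Y$ independent of $\Sigma$. Define $Z_i=V_i\cap V$ separately at each prime, making a fixed choice if the two lines coincide.

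Since $\II(Y;Y')\approx0$, Pinsker's inequality shows that the law of $(V_i,Z_i,V)$ is at negligible distance from that of $(Y,X,Y')$. Also, $Z_i$ is independent of $\Sigma$ given $V_i$. By \eqref{plane}, applied to $S$ and to $\{q\}$, we get
\begin{equation}\label{section}
\HH(Z_i\mid\Sigma)\approx h(S)\quad\text{and}\quad\HH(Z_{i,q}\mid\Sigma)\approx\HH(X_q\mid Y)\approx h_q.
\end{equation}
Likewise, the law of $(Z,V_1,Z_1)$ is at negligible distance from that of $(X,Y,X')$. So by Lemma~\ref{collisions}, except with negligible probability, the lines $V_1,V_2,V_3,V$ are distinct and $Z\notin V$ at every prime. In that case $Z_1$ and $Z_2$ determine $V$. Thus $\HH(Z_1,Z_2\mid\Sigma)\approx2h(S)$, and $\II(Z_1;Z_2\mid\Sigma)\approx0$.

Condition on a value of $\Sigma$ with $V_1,V_2,V_3$ distinct at every prime. At each prime, choose affine coordinates in which these lines are vertical. Let $z_i\in\prod_{q\in S}\Bbbk_q$ be the tuple of ordinates of $Z_i$, and set $z_1=z_2=z_3=0$ if $Z\in V$ at some prime. Collinearity gives $z_3=az_1+bz_2$, where $a$ and $b$ are invertible and depend only on $\Sigma$. Let $d$ be the Ruzsa distance between the conditional laws of $az_1$ and $-bz_2$. By Pinsker's inequality and \eqref{section},
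\[
\E d\approx\HH(z_3\mid\Sigma)-\tfrac12\HH(z_1\mid\Sigma)-\tfrac12\HH(z_2\mid\Sigma)\approx0.
\]
In particular, $d\leq\epsilon_0$ except with negligible probability. The additive groups of the fields $\Bbbk_q$ have pairwise coprime orders. Applying Lemma~\ref{coprime} and averaging over $\Sigma$, we get
\[
\sum_{q\in S}\HH(Z_{1,q}\mid\Sigma)\leq\HH(Z_1\mid\Sigma)
\]
up to a negligible error. By \eqref{section}, this is the required inequality.
\end{proof}

\section{Proof of Proposition~\ref{example}}\label{sec_example}

Let $r=\lfloor(n/2)^{1/3}\rfloor$. Take the integer points $(x,y)$ with $1\leq x\leq r$ and $1\leq y\leq2r^2$, and the lines $y=ax+b$ with integers $1\leq a\leq r$ and $1\leq b\leq2r^2$. Add points and lines without incidences until there are $n$ of each. The lines with $b\leq r^2$ already give $r^4$ incidences.

Consider a fan formed by the point $(x_0,y_0)$ and the line $y=a_0x+b_0$. If a spoke has slope $a$ and meets this line at abscissa $x$, then
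\[
(a-a_0)(x-x_0)=a_0x_0+b_0-y_0\neq0.
\]
So the spokes correspond to distinct divisors of a nonzero integer of size $O(r^2)$. The divisor bound completes the proof.\qed

\section{Remarks}\label{sec_remark}

\noindent 1. The only property of the real plane that we used is \eqref{st}, together with the passage to algebraic coordinates. Since \eqref{st} also holds over $\mathbb{C}$ \cite{Toth,Zahl}, Theorem~\ref{main} is valid for complex arrangements. We have not optimized $c$, and the use of ultraproducts gives no value for $n_0$.

\medskip

\noindent 2. We expect that $(\log n)^c$ can be replaced by $c\log n/\log\log n$ in Theorem~\ref{main}, which would match Proposition~\ref{example}. That example also shows that a power saving for triangles cannot come from finding fans of polynomial size. From below, Suk and Tomon \cite{ST} constructed triangle-free arrangements with $n^{7/6+o(1)}$ incidences, and arrangements without $k$-fans with $n^{4/3-\Theta(1/k)}$ incidences.

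\medskip

\noindent 3. It would be interesting to obtain a comparable saving for $k$-cliques with $k\geq4$, or for the three-dimensional problems of Suk and Zeng \cite{SZ}. The argument above relies on \eqref{moore}, and we do not know a substitute for it in either setting.

\begin{thebibliography}{99}

\bibitem{BF} M. Balko and N. Frankl. On forbidden configurations in point-line incidence graphs. arXiv:2409.00954, 2024.

\bibitem{BMP} P. Brass, W. Moser, and J. Pach. \textit{Research Problems in Discrete Geometry}. Springer, 2005.

\bibitem{Christ} M. Christ. Extremizers of a Radon transform inequality. In \textit{Advances in Analysis: The Legacy of Elias M. Stein}. Princeton University Press, 2014.

\bibitem{CMPSY} E. Croot, J. Mao, C. Pohoata, A. Sheffer, and C. H. Yip. A combinatorial large sieve for Sidon sets, distances, and norm forms. arXiv:2606.17487, 2026.

\bibitem{CSY} G. Currier, J. Solymosi, and H.-H. H. Yu. On the structure of extremal point-line arrangements. arXiv:2409.06115, 2024.

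\bibitem{DGOS} Z. Dvir, A. Garg, R. Oliveira, and J. Solymosi. Rank bounds for design matrices with block entries and geometric applications. \textit{Discrete Anal.}, 2018.

\bibitem{ES} G. Elek and B. Szegedy. A measure-theoretic approach to the theory of dense hypergraphs. \textit{Adv. Math.}, 231:1731--1772, 2012.

\bibitem{Forster} J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \textit{J. Comput. System Sci.}, 65:612--625, 2002.

\bibitem{Fox} J. Fox. A new proof of the graph removal lemma. \textit{Ann. of Math.}, 174:561--579, 2011.

\bibitem{GMT} B. Green, F. Manners, and T. Tao. Sumsets and entropy revisited. arXiv:2306.13403, 2023.

\bibitem{GK} L. Guth and N. H. Katz. On the Erd\H{o}s distinct distances problem in the plane. \textit{Ann. of Math.}, 181:155--190, 2015.

\bibitem{GS} L. Guth and O. Silier. Sharp Szemer\'edi--Trotter constructions in the plane. Preprint, 2021.

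\bibitem{MS} M. Mirzaei and A. Suk. On grids in point-line arrangements in the plane. \textit{Discrete Comput. Geom.}, 65:1232--1243, 2021.

\bibitem{OD} R. O'Donnell. \textit{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{Sol} J. Solymosi. Dense arrangements are locally very dense I. \textit{SIAM J. Discrete Math.}, 20:623--627, 2006.

\bibitem{SdZ} S. Stevens and F. de Zeeuw. An improved point-line incidence bound over arbitrary fields. \textit{Bull. Lond. Math. Soc.}, 49:842--858, 2017.

\bibitem{ST} A. Suk and I. Tomon. Hasse diagrams with large chromatic number. \textit{Bull. Lond. Math. Soc.}, 53:747--758, 2021.

\bibitem{SZ} A. Suk and J. Zeng. On cliques in three-dimensional dense point-line arrangements. arXiv:2311.04804, 2023.

\bibitem{SZh} A. Suk and S. Zhou. Extremal structure in dense arrangements of $k$-intersecting curves. arXiv:2605.20705, 2026.

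\bibitem{SzT} E. Szemer\'edi and W. T. Trotter. Extremal problems in discrete geometry. \textit{Combinatorica}, 3:381--392, 1983.

\bibitem{Toth} C. D. T\'oth. The Szemer\'edi--Trotter theorem in the complex plane. \textit{Combinatorica}, 35:95--126, 2015.

\bibitem{Zahl} J. Zahl. A Szemer\'edi--Trotter type theorem in $\mathbb{R}^4$. \textit{Discrete Comput. Geom.}, 54:513--572, 2015.

\end{thebibliography}
\end{document}
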